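\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\pd}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\jb}[1]{\langle #1 \rangle}
\newcommand{\Tr}{\mathop{\rm Tr}}
\newcommand{\Ran}{\mathop{\rm Ran}}
\newcommand{\dist}{\mathop{\rm dist}}
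\newcommand{\pf}{\noindent{\bf Proof.}\quad}
\newcommand{\epf}{\hspace*{\fill}{\bf\small Q.E.D.}\medskip}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} #2\par\nobreak\smallskip}

\begin{document}

\title{Thermalization of a Localized Mode in a Classical Crystal with an Anharmonic Defect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We add a weak anharmonic potential at one site of an infinite classical harmonic crystal which has a localized mode. Without this potential the energy of the mode is conserved, and the Gibbs measure is not ergodic. Suppose that an even harmonic of the mode lies in the phonon band, and that the anharmonic spring has different stiffnesses at large extension and at large compression. We prove that, at any positive temperature, the Gibbs measure is mixing for every sufficiently small non-zero coupling constant. The dynamics is Hamiltonian, with no added noise, and the coupling constant stays fixed as the time tends to infinity.
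\end{abstract}

\section{Introduction}

We study the infinite system of oscillators
\begin{equation}\label{eq}
\ddot q+Aq+\la V'(q_0)\,e_0=0,\qquad q=(q_j)_{j\in\Z^d}.
\end{equation}
Here $A$ is a bounded real symmetric matrix of finite range with $A\ge c>0$, the vector $e_0$ is the unit vector at the origin, and $\la$ is a small parameter. The question is whether the anharmonic term brings a {\it localized mode} of $A$ into thermal equilibrium with the rest of the crystal.

The Hamiltonian of \eqref{eq} is
\[
H(q,p)=\tfrac12(p,p)+\tfrac12(q,Aq)+\la V(q_0).
\]
Fix an inverse temperature $\beta>0$. Let $\gamma$ be the centered Gaussian measure under which $q$ and $p$ are independent, with covariances $(\beta A)^{-1}$ and $\beta^{-1}$. The Gibbs measure is
\[
d\mu=\text{const}\cdot e^{-\beta\la V(q_0)}\,d\gamma .
\]
Write $\jb{t}=1+|t|$. Our $V'$ is Lipschitz, so \eqref{eq} defines a global flow $\Phi_t$ on the space of $x=(q,p)$ with $\sum_j\jb{j}^{-d-1}(q_j^2+p_j^2)<\infty$. Approximation by finite boxes shows that $\Phi_t$ preserves $\mu$; see \cite{LLL}. The flow is {\it mixing} if
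\begin{equation}\label{mix}
\lim_{|t|\to\infty}\int f\circ\Phi_t\cdot g\,d\mu=\int f\,d\mu\int g\,d\mu
\qquad\text{for all }f,g\in L^2(\mu).
\end{equation}

The case $\la=0$ is well understood. The flow is mixing if the spectrum of $A$ is absolutely continuous \cite{LL}. If $A$ has an eigenvalue, the energy of the corresponding mode is conserved, and the flow is not even ergodic \cite{CM,LL}. See \cite{BM} for a recent detailed study of one harmonic oscillator coupled to a chain.

For an anharmonic system coupled to a harmonic bath, mixing was proved by Jak\v si\'c and Pillet \cite{JP}; see also \cite{EPR}. These works need a bath whose spectral density vanishes on no interval, so that fresh randomness keeps arriving. A crystal is not such a bath. Its spectrum is bounded, the thermal force is an entire function of time, and the past of this force determines its future. Dhar and Wagh \cite{DW} pointed out that no general proof of equilibration is known for nonlinear potentials, and they tested the common belief that nonlinearity should help. For a hard quartic defect their simulations showed persistent localized oscillations instead.

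More is known in two neighbouring problems. For quantum systems, return to equilibrium has been proved for small bounded perturbations of mixing harmonic systems \cite{Ma,FL}, and for finite-level systems under a Fermi golden rule condition \cite{JP2,BFS}. These proofs do not carry over to \eqref{eq}, whose linearized flow may grow exponentially. At zero temperature, a discrete mode loses energy when one of its harmonics resonates with the continuum \cite{Si,SW,TY}. We use this mechanism too. But at positive temperature the solution has infinite energy, is never small, and is excited again and again by incoming waves.

We work under the following assumptions.

\medskip
\noindent{\bf Assumption A0}: Localized mode. The matrix $A$ has one eigenvalue $\Omega^2$, which is simple and isolated, and the rest of its spectrum is absolutely continuous. The spectral measure of $\sqrt A$ in the vector $e_0$ is $\rho\,\delta_\Omega+\sigma(\omega)\,d\omega$ with $\rho>0$.

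\medskip
\noindent{\bf Assumption A1}: Dispersion and resonance. We have
\begin{equation}\label{disp}
S_c(t):=\int_0^\infty\frac{\sin\omega t}{\omega}\,\sigma(\omega)\,d\omega=O(\jb{t}^{-3/2}).
\end{equation}
In particular $\sigma$ is continuous. For some integer $k\ge1$, the frequency $\omega_*=2k\Omega$ satisfies $\sigma(\omega_*)>0$.

\medskip
\noindent{\bf Assumption A2}: Anharmonicity. The potential $V$ is smooth, its derivatives of order two and higher are bounded, and the limits
\[
c_\pm=\lim_{r\to\pm\infty}V'(r)/r
\]
exist and satisfy $c_+\ne c_-$.

\medskip
The basic example is the pinned lattice with one weakened spring,
\begin{equation}\label{example}
A=-\Delta+m^2-\kappa\,(e_0,\cdot)\,e_0,\qquad d=1\ \text{ or }\ d\ge3 ,
\end{equation}
where $\kappa>0$ is such that $A$ has an eigenvalue in $(0,m^2)$. We check in Section 2.1 that A0 and \eqref{disp} hold, and that the resonance condition is automatic when $m^2<4d/3$. Assumption A2 leaves $V$ arbitrary on bounded sets. A simple choice is $V(r)=r\sqrt{1+r^2}$, which has a cubic anharmonicity at the origin.

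\begin{theorem}\label{th:main}
Suppose that A0--A2 hold, and let $\beta>0$. There is $\la_0>0$ such that the flow $\Phi_t$ is mixing with respect to $\mu$ whenever $0<|\la|<\la_0$. Consequently, for every probability measure $\mu_0\ll\mu$ and every bounded measurable $f$,
\[
\lim_{t\to\pm\infty}\int f\circ\Phi_t\,d\mu_0=\int f\,d\mu .
\]
\end{theorem}

For instance, the localized mode may start at a temperature different from that of the crystal. It still ends in equilibrium with it. To our knowledge this is the first proof that an anharmonic perturbation restores ergodicity in a classical crystal with a localized mode. The theorem does not cover a mode above the whole band, as created by a light isotope, nor a potential of quartic growth. It gives no rate in \eqref{mix}.

The proof has three parts.

\medskip
1. {\bf Linearized dynamics}: A solution of the linearized equation at the defect is bounded by the radiation it emits in the band. The constant in this bound is random and has eight moments.

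2. {\bf Linear response}: By duality, the effect of a kick $p_0\to p_0+\al$ can be cancelled, in the remote past and future, by a small change of the incoming waves. Gaussian integration by parts then shows that correlations between the remote past and the remote future are Lipschitz in $\al$, uniformly in the time separation.

3. {\bf Mixing}: An event which is determined both by the remote past and by the remote future is therefore changed by the kick with probability $O(\al^2)$. This forces it to be trivial.

\medskip
The main difficulty is in the first part. There are arbitrarily long intervals on which the linearized equation does not radiate, and its solutions may grow exponentially there. To detect radiation one needs band-limited test functions, and these cannot decay exponentially. Thus a large peak can hide the radiation emitted elsewhere. We remove the peaks with band-limited multipliers, in the spirit of Beurling and Malliavin \cite{BeM}, using the Toeplitz formulation of Makarov and Poltoratski \cite{MP}.

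The second part uses approximate integration by parts, as in Hairer and Mattingly \cite{HM}. Our shift cannot be adapted to a filtration, so we compute its divergence as a trace in path space. The choice of the shift by least squares, and the splitting of a response into a shadowing term and a divergence, are familiar from hyperbolic dynamics \cite{WHB,Ni}. The comparison of forward and backward weak limits in the third part follows Coud\`ene \cite{Co}.

\medskip
\noindent{\bf Resonance and the phase of the mode}

\smallskip
To see where A1 and A2 enter, write $c_\pm=\bar c\pm\hat c$. For large $r$, the function $V'(r)$ is close to
\[
V_\infty'(r):=\bar c\,r+\hat c\,|r|,\qquad \hat c\ne0 .
\]
If $q_0(t)\approx R\cos(\Omega t+\theta)$ with $R$ large, then $\la V'(q_0)$ has a component at the frequency $\omega_*$ with complex amplitude
\begin{equation}\label{bk}
\la\,\hat c\,b_k\,R\,e^{2ik\theta},\qquad
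b_k=\frac1{2\pi}\int_0^{2\pi}|\cos\tau|\,e^{-2ik\tau}d\tau=\frac2\pi\,\frac{(-1)^{k+1}}{4k^2-1}.
\end{equation}
This component is radiated, and so the mode is damped. Moreover the map $(R,\theta)\mapsto Re^{2ik\theta}$ is a local diffeomorphism. Hence the outgoing wave records any small change of the amplitude or of the phase, and by time reversal an incoming wave can correct both. When $R$ is not large we wait for a thermal fluctuation which makes $q_0$ large.

\section{The kicked dynamics: The set up}

By rescaling $x$ and $V$ we may take $\beta=1$. In Sections 2 and 3 the constants $C$ and $c$ depend only on $A$ and $V$, unless we say otherwise. We always assume that $\la\neq0$ is small. In particular $d\mu/d\gamma\in L^4(\gamma)$.

\subsection{The harmonic system}

Let $\cH$ be the Cameron--Martin space of $\gamma$, with $|x|_\cH^2=(q,Aq)+(p,p)$. The harmonic motion of the site $0$ is
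\[
\zeta_x(t)=\big(\cos(t\sqrt A)\,q+A^{-1/2}\sin(t\sqrt A)\,p\big)_0 .
\]
It is the sum of an oscillation of frequency $\Omega$ and a phonon part $\xi_x(t)$. Under $\gamma$, the function $\xi=\xi_x$ is a smooth stationary Gaussian process. Since $\sigma$ is bounded and has compact support in $(0,\infty)$,
\begin{equation}\label{CM}
\norm{\xi_h}_{H^2(\R)}\le C|h|_\cH\qquad(h\in\cH).
\end{equation}
We shall use the Gaussian concentration inequality \cite{Bo}: if $\Psi$ is measurable and $|\Psi(x+h)-\Psi(x)|\le K|h|_\cH$, then
\begin{equation}\label{conc}
\gamma\Big(\Big|\Psi-\int\Psi\, d\gamma\Big|>s\Big)\le2e^{-s^2/2K^2}.
\end{equation}

Put
\[
S(t)=\rho\,\Omega^{-1}\sin\Omega t+S_c(t),\qquad G=S_c\,1_{t>0},\qquad G'=S_c'\,1_{t>0}.
\]
Since $S_c$ is band-limited, \eqref{disp} gives $|G|+|G'|\le C\jb{t}^{-3/2}$. Fix $\nu>0$ and a real even Schwartz function $\phi$ such that $0\le\hat\phi\le1$, $\hat\phi$ is supported in $\{\sigma(|\omega|)>0\}$, and $\hat\phi=1$ on $[\omega_*-2\nu,\omega_*+2\nu]$. For real $h\in L^2(\R)$,
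\begin{equation}\label{passive}
\int h\,(G'*h)\,dt=\frac12\int_0^\infty\sigma(\omega)|\hat h(\omega)|^2d\omega\ge c\norm{\phi*h}_{L^2}^2 .
\end{equation}

By the spectral theorem, every real Schwartz function with Fourier support in that of $\phi$ equals $\zeta_h=\xi_h$ for some $h\in\cH$. Likewise there are vectors $\pi_\tau,\tilde\pi_\tau\in\cH$, continuous in $\tau$ and of constant norm, and vectors $h_1,h_2\in\cH$, such that
\begin{equation}\label{vectors}
\zeta_{\pi_\tau}=S_c(\cdot-\tau),\quad \zeta_{\tilde\pi_\tau}=\phi(\cdot-\tau),\quad
\zeta_{h_1}=\cos\Omega t,\quad \zeta_{h_2}=\sin\Omega t .
\end{equation}

Let us check the example \eqref{example}. Its band is $[m,M]$ with $M^2=m^2+4d$. Let $F_0(\omega)=(e_0,(-\Delta+m^2-(\omega+i0)^2)^{-1}e_0)$. The formula for a rank one perturbation gives A0, with
\[
\sigma(\omega)=\frac{2\omega}\pi\,\frac{\mathop{\rm Im}F_0(\omega)}{|1-\kappa F_0(\omega)|^2},
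\]
and this is positive on $(m,M)$. For $d=1$ we get
\[
\sigma=\frac{2\omega s}{\pi(s^2+\kappa^2)},\qquad s=\sqrt{(\omega^2-m^2)(M^2-\omega^2)},
\]
and \eqref{disp} follows. For $d\ge3$, stationary phase shows that $F_0$ is the Fourier transform of an $O(\jb{t}^{-3/2})$ function. The function $1-\kappa F_0$ has no zero in $[m,M]$, because it is negative at $m$, non-real inside, and positive at $M$. Wiener's lemma in the convolution algebra of $O(\jb t^{-3/2})$ functions then gives \eqref{disp}. Finally, since $\Omega<m$, the first even multiple of $\Omega$ above $m$ is at most $2m$. It lies in the open band if $2m<M$, that is, if $m^2<4d/3$.

\subsection{Equations}

Let $K_\al$ be the map $p_0\to p_0+\al$, where $|\al|\le1$. The {\it kicked path} $Q(t)=Q^\al(t)$ is the coordinate $q_0$ of $\Phi_tx$ for $t\le0$, and of $\Phi_tK_\al x$ for $t>0$. For a measure $F$ on $\R$ define
\[
\cS F(t)=\int_{[0,t]}S(t-\tau)\,dF(\tau)\quad(t\ge0),\qquad
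\cS F(t)=-\int_{(t,0)}S(t-\tau)\,dF(\tau)\quad(t<0).
\]
We identify a function $g$ with the measure $g\,dt$. Duhamel's formula reads
\begin{equation}\label{Q.eq}
Q=\zeta_x+\cS(\al\delta_0+g),\qquad g=-\la V'(Q).
\end{equation}
This is a Volterra equation in each time direction. For $X\in\cH$, the derivative $y=\pd_\al Q+D_XQ$ is the unique solution of
\begin{equation}\label{lin}
y=\zeta_X+\cS(\delta_0-ay),\qquad a(t)=\la V''(Q(t)).
\end{equation}

We split the path as
\[
Q=r+\xi+\eta,\qquad \ddot r+\Omega^2r=\rho g\quad(t\ne0).
\]
Here $r$ is the contribution of the localized mode, and $\eta=\al S_c+G*(g1_{t>0})$ for $t>0$. For $t<0$ there is the time-reversed formula, without $\al$. The amplitude of the mode is $R=(r^2+\Omega^{-2}\dot r^2)^{1/2}$.

\subsection{Damping of the localized mode}

We first bound the anharmonic force in terms of the Gaussian data. Let
\[
\Xi=1+|\xi|+|\dot\xi|,\qquad R_*=1+R(0-)+|\xi(0)|,\qquad \Gamma(t)=\la^2\jb{\la^2t}^{-3/2},
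\]
and define $Y>0$ by
\[
Y^2=\Gamma*\Xi^2+R_*^2\,\Gamma .
\]
The function $Y$ does not depend on $\al$, and it is typically of order one.

\begin{lemma}\label{th:damp}
For small $\la$, for $|\al|\le1$ and for $t\ne0$, we have $|g|+|\eta|+|\dot\eta|\le CY$.
\end{lemma}

\pf By time reversal it suffices to treat positive times.

\step{1}{A weight}
Fix $t_0>0$ and let $D=D_0\la^{-2}$, where the constant $D_0\ge1$ is chosen below. Put $w(t)=\jb{(t_0-t)/D}^{-3/4}$. In this proof $\norm\cdot$ is the norm of $L^2(0,t_0)$, and $h=wg1_{(0,t_0)}$. For $\tau<t\le t_0$,
\[
0\le\frac{w(t)}{w(\tau)}-1\le\min\Big\{\frac{t-\tau}D,\ \Big(\frac{t-\tau}{D+t_0-t}\Big)^{3/4}\Big\}.
\]
Hence the operator with kernel $\jb{t-\tau}^{-3/2}(w(t)/w(\tau)-1)1_{\tau<t}$ has norm at most $CD^{-1/2}$. To see this, use Young's inequality where $t-\tau\le D$ and the Hilbert--Schmidt norm elsewhere. It follows that $\norm{w\eta}\le C(\norm{w\Xi}+\norm h)$. The Schwarz inequality gives $|\eta(t_0)|\le C(1+\norm h)$. Since $|g|\le C|\la|(1+|Q|)$, we obtain
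\begin{equation}\label{h.est}
\norm h\le C|\la|\,(\norm{wR}+\norm{w\Xi}).
\end{equation}

\step{2}{Energy balance}
We have
\[
\frac d{dt}\Big(\frac{\Omega^2R^2}{2\rho}+\la V(Q)\Big)=g\dot r-g\dot Q=-g\big(\dot\xi+\al S_c'+G'*(g1_{t>0})\big).
\]
Multiply by $w^2$ and integrate over $(0,t_0)$. Using \eqref{passive}, Step 1 and $|(w^2)'|\le Cw^2/D$, we get
\begin{equation}\label{energy}
\begin{split}
R(t_0)^2+\norm{\phi*h}_{L^2(\R)}^2\le C\Big\{&w(0)^2R_*^2+1+\xi(t_0)^2+\norm{w\Xi}^2+\norm h\norm{w\Xi}\\
&+(|\la|+D^{-1/2})\norm h^2+D^{-1}\norm{wR}^2\Big\}.
\end{split}
\end{equation}

\step{3}{Lower bound on the radiation}
We claim that
\begin{equation}\label{coer}
\la^2\norm{wR}^2\le C\norm{\phi*h}_{L^2(\R)}^2+C\la^2\big(\norm{w\Xi}^2+R(t_0)^2+w(0)^2R_*^2\big).
\end{equation}
Fix $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\int\chi^2=1$. For large $\ell_1$ let $\varphi(\tau)=\ell_1^{-1}\chi(\tau/\ell_1)e^{i\omega_*\tau}$. Then $|\hat\varphi|\le C\hat\phi+C/\ell_1$, and so
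\[
\norm{\varphi*h}\le C\norm{\phi*h}_{L^2(\R)}+C\ell_1^{-1}\norm h .
\]

Let $\ell_1\le t\le t_0-\ell_1$. On $[t-\ell_1,t+\ell_1]$, the function $r$ differs from a harmonic oscillation of amplitude $R(t)$ by at most $C\int_{t-\ell_1}^{t+\ell_1}|g|$. Also $w/w(t)=1+O(\ell_1/D)$ there. Recall that $V'$ is Lipschitz and that $V'(r)=V'_\infty(r)+o(|r|)$. Thus \eqref{bk} gives, for $\ell_1$ large and then $\la$ small,
\[
|\varphi*h(t)|\ge|\la|\,w(t)\Big(cR(t)-C(\ell_1)\int_{t-\ell_1}^{t+\ell_1}(\Xi+|\eta|+|g|)\Big),
\]
with $c$ independent of $\ell_1$. Within distance $\ell_1$ of an end point of $(0,t_0)$ we use $|\dot R|\le C|g|$ instead. The norm of $wR$ over those parts is at most $C(\ell_1)(R(t_0)+w(0)R_*+\norm h)$. Now take $L^2$ norms and use \eqref{h.est}. The terms containing $\norm h$ are absorbed if we first fix $\ell_1$ large and then take $\la$ small. This proves \eqref{coer}.

\step{4}{Conclusion}
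Combine \eqref{h.est}, \eqref{energy} and \eqref{coer}. For $D_0$ large and $\la$ small,
\[
R(t_0)^2\le C\big(w(0)^2R_*^2+1+\xi(t_0)^2+\norm{w\Xi}^2\big).
\]
The function $\la^2w(t)^2$ is comparable to $\Gamma(t_0-t)$. With the Sobolev inequality for $\xi(t_0)$, we conclude that $|\la|(1+R+|\xi|)\le CY$. Moreover $Y\ge c$. From $\jb\cdot^{-3/2}*\Gamma\le C\Gamma$ we also have $\jb\cdot^{-3/2}*Y\le CY$. The lemma now follows from
\[
|g|\le CY+C|\la||\eta|,\qquad |\eta|+|\dot\eta|\le C+C\jb\cdot^{-3/2}*|g1_{t>0}|,
\]
by taking the supremum of $|g|/Y$ over $(0,t_0)$.
\epf

\subsection{Good blocks}

Keep $\chi$ as above. Fix a Schwartz function $\tilde\chi\ge0$ with Fourier support in $[-1,1]$ and with $\tilde\chi\ge1$ on $[-1,1]$. Let $\ell\ge1/\nu$ be large and let $L\ge\ell^2$. We divide the time axis into blocks $I_n=[nL,(n+1)L]$.

Let $a$ be a measurable function with
\begin{equation}\label{a.bd}
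|a(t)|\le|\la|\norm{V''}_\infty .
\end{equation}
We call $I_n$ {\it good} for $a$ if it contains an interval $[t_*-\ell,t_*+\ell]$ such that, for all $\theta$,
\begin{equation}\label{good}
\Big|\int a(t)\cos(\Omega t+\theta)\,e^{-i\omega_*t}\,(\chi\tilde\chi)\Big(\frac{t-t_*}\ell\Big)dt\Big|\ge c_0|\la|\ell,\qquad c_0=\tfrac12|\hat c\,b_k|\int\chi\tilde\chi .
\end{equation}
Otherwise $I_n$ is {\it bad}.

Let $V''_\infty(r)=\bar c+\hat c\mathop{\rm sgn}r$. The mean value of $V''_\infty(\cos\tau)\cos(\tau+\theta)e^{-2ik\tau}$ is
\[
\hat c\,b_k(\cos\theta+2ik\sin\theta),
\]
whose modulus is at least $|\hat c\,b_k|$. So if $\ell$ is large, the functions $a=\la V''_\infty(\cos(\Omega t+\theta_0))$ satisfy \eqref{good} for all $t_*$ and $\theta_0$, even with $\frac32c_0$ in place of $c_0$.

\begin{lemma}\label{th:blocks}
Let $\ell$ be large and $\e>0$. There is $L\ge\ell^2$ such that, for small $\la$, for $|\al|\le1$ and for every finite set $\Sigma\subset\Z$,
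\[
\gamma\big(I_n\text{ is bad for }a=\la V''(Q)\text{ for all }n\in \Sigma\big)\le\e^{|\Sigma|}.
\]
\end{lemma}

\pf We find two conditions on the Gaussian data which together make a block good.

\step{1}{The size of $Y$}
Assume $L\le\la^{-2}$. Then $Y\le CY(nL)$ on $I_n$. The function $\Psi=(\sum_{n\in \Sigma}Y(nL)^2)^{1/2}$ has mean at most $C|\Sigma|^{1/2}$. Since $\sum_n\Gamma(t-nL)\le C$, it is Lipschitz along $\cH$ with constant $C$, by \eqref{CM}. So \eqref{conc} gives $K=K(\e)$, independent of $L$, such that
\begin{equation}\label{prob1}
\gamma\big(Y(nL)>K\text{ for all }n\in \Sigma\big)\le(\e/2)^{2|\Sigma|}.
\end{equation}

\step{2}{Large oscillations}
We claim that for each $K'$ there is $K_0$ with the following property. If
\[
\norm{Q-R_0\cos(\Omega t+\theta_0)}_{C^1[t_*-\ell,t_*+\ell]}\le K',\qquad R_0\ge K_0,
\]
then \eqref{good} holds for $a=\la V''(Q)$.

To prove this we may take $t_*=0$. Consider a sequence with $R_j\to\infty$ and $Q_j/R_j\to f:=\cos(\Omega t+\theta_0)$ in $C^1$. On every subinterval $[t_1,t_2]$,
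\[
\int_{t_1}^{t_2}V''(Q_j)\frac{\dot Q_j}{R_j}\,dt=\Big[\frac{V'(Q_j)}{R_j}\Big]_{t_1}^{t_2}\longrightarrow\big[V'_\infty(f)\big]_{t_1}^{t_2}=\int_{t_1}^{t_2}V''_\infty(f)\dot f\,dt .
\]
Hence $V''(Q_j)\to V''_\infty(f)$ weakly$^*$ in $L^\infty$. The limit satisfies \eqref{good} with a margin, and the claim follows by compactness.

\step{3}{A pattern in the phonon field}
Let $J=[-2\ell-1,2\ell+1]$. Choose a smooth $\xi_*$ which vanishes on $[-2\ell-1,-1]$ and equals $2K_0\cos\Omega\tau$ on $[1,2\ell+1]$. Put
\[
P_t=\big(1-\norm{\xi(t+\cdot)-\xi_*}_{H^2(J)}\big)_+ .
\]
Suppose that $t+J\subset I_n$, $P_t>0$ and $Y(nL)\le K$. By Lemma \ref{th:damp}, on $t+J$ we have $Q=r_0+\xi_*(\cdot-t)+O(1+\ell K)$ in $C^1$, where $r_0$ is a harmonic oscillation of frequency $\Omega$. On one of the two halves of the window, $r_0+\xi_*(\cdot-t)$ has amplitude at least $K_0$. We choose $K_0$ by Step 2 with $K'=C(1+\ell K)$. Then $I_n$ is good.

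The functions $\xi_h$, $h\in\cH$, are dense in $H^2(J)$. Indeed, a compactly supported distribution which annihilates them has an entire Fourier transform vanishing on an interval. So the law of $\xi$ has full support in $H^2(J)$, and $p_*=\int P_t\,d\gamma$ is positive.

Let $\Psi$ be the integral of $P_t$ over those $t$ for which $t+J\subset I_n$ for some $n\in \Sigma$. Its mean is at least $p_*L|\Sigma|/2$. By \eqref{CM}, its Lipschitz constant is at most $C(\ell L|\Sigma|)^{1/2}$. For $L$ large, \eqref{conc} gives
\begin{equation}\label{prob2}
\gamma(\Psi=0)\le2\exp(-cp_*^2L|\Sigma|/\ell)\le(\e/2)^{2|\Sigma|}.
\end{equation}

If all the blocks in $\Sigma$ are bad, then the event in \eqref{prob1} or the one in \eqref{prob2} occurs for some subset of $\Sigma$ with at least $|\Sigma|/2$ elements. Summing over the $2^{|\Sigma|}$ ways of splitting $\Sigma$ into two parts proves the lemma.
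\epf

\section{The linearized dynamics: The estimates}

This section is deterministic. Let $a$ satisfy \eqref{a.bd}. For real $z\in C_c^\infty(\R)$ define
\begin{equation}\label{adj}
\begin{gathered}
f_z=\ddot z+\Omega^2z,\qquad \psi_z(t)=\rho z(t)+\int_0^\infty G(\tau)f_z(t+\tau)\,d\tau,\\
\cR z=f_z+a\psi_z,\qquad \cO z=\phi*f_z .
\end{gathered}
\end{equation}
Thus $\psi_z$ is the response of the harmonic crystal, run backward in time, to the force $f_z$. The term $\cR z$ is the error in the linearized equation, and $\cO z$ is the part of the force which radiates near $\omega_*$. Put
\[
\e_j(z)=\norm{\cR z}_{L^2(I_j)}+\norm{\cO z}_{L^2(I_j)} .
\]

Given a constant $C_1\ge1$, define
\begin{equation}\label{Lambda}
\Lambda_n=\sup\ \jb{n-n_0}^{-1/4}\prod_{i=1}^N\Big(C_1\jb{n_i-n_{i-1}}^{-1/4}\Big).
\end{equation}
The supremum is over all $N\ge0$ and all chains $n_0<\dots<n_N$ such that at least $N/2$ of the blocks $I_{n_0},\dots,I_{n_{N-1}}$ are bad. Note that $\Lambda_n\ge1$. The main result of this section is the following.

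\begin{proposition}\label{th:obs}
There is a constant $C_1$ such that the following holds for all large $\ell$, all $L\ge\ell^2$, and all $\la\ne0$ with $|\la|$ small depending on $L$. For every $a$ satisfying \eqref{a.bd}, every $z\in C_c^\infty(\R)$ and every $n$,
\begin{equation}\label{obs}
\norm z_{H^2(I_n)}+\sup_{I_n}|\psi_z|\le C(\la,L)\,\Lambda_n\sum_j\jb{n-j}^{-5/4}\e_j(z).
\end{equation}
\end{proposition}

\subsection{Band-limited multipliers}

\begin{lemma}\label{th:mult}
Let $\vt$ be a real Lipschitz function whose derivative has compact support, and let
\[
\mathcal V=\{We^\vt:\ W\in L^2(\R),\ \mathop{\rm supp}\hat W\subset[-\nu,\nu]\}.
\]
Suppose that $g_1,\dots,g_n\in H^1(\R)$ have disjoint supports, that $\norm{g_i}_{L^2}=1$, and that $|g_i|\le1$. Then
\[
\sum_i\dist\nolimits_{L^2}(g_i,\mathcal V)^2\le C(\nu)\Big(\sum_i\norm{g_i'}_{L^2}^2+\norm{\vt'}_{L^2}^2\Big).
\]
\end{lemma}

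\pf Let $\tilde\vt$ be the conjugate function of $\vt$, so that $\|\tilde\vt'\|_{L^2}=\norm{\vt'}_{L^2}$. The function $e^{\vt+i\tilde\vt}$ and its inverse are bounded and analytic in the upper half plane. Let $P_\pm$ be the projections onto positive and negative frequencies, and put
\[
\Theta=\nu t+\tilde\vt,\qquad Q_1=e^{-i\Theta}P_-e^{i\Theta},\qquad Q_2=e^{i\Theta}P_+e^{-i\Theta}.
\]
The spectrum of $W$ lies in $[-\nu,\infty)$ if and only if $e^{i\nu t}We^{\vt+i\tilde\vt}$ is in the Hardy space. This means that $Q_1(We^\vt)=0$. Similarly, it lies in $(-\infty,\nu]$ if and only if $Q_2(We^\vt)=0$. Hence $\mathcal V=\ker(Q_1+Q_2)$.

By Plancherel's theorem,
\[
\norm{Q_1g}+\norm{Q_2g}\le2\nu^{-1}\big(\norm{g'}+\|g\tilde\vt'\|\big).
\]
Let $u=e^{2i\tilde\vt}$. The operator $Q_1Q_2$ has the same Hilbert--Schmidt norm as the Hankel operator $P_-e^{2i\nu t}uP_+$. Therefore
\[
\norm{Q_1Q_2}_{HS}^2=C\int_0^\infty\omega\,|\hat u(-\omega-2\nu)|^2d\omega\le C\nu^{-1}\norm{u'}^2\le C\nu^{-1}\norm{\vt'}^2 .
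\]

Write $Q_1+Q_2=EE^*$, where $E(g,h)=g+h$ on $\Ran Q_1\oplus\Ran Q_2$. Then
\[
E^*E=\begin{pmatrix}1&Q_1Q_2\\ Q_2Q_1&1\end{pmatrix}.
\]
So the spectral projection $\Pi$ of $Q_1+Q_2$ onto $(0,\frac12]$ has rank at most $4\norm{Q_1Q_2}_{HS}^2$. The projection onto $\mathcal V^\perp$ is bounded above by $2(Q_1+Q_2)+\Pi$. We apply this to the orthonormal system $g_i$ and sum. Since $\sum_i\|g_i\tilde\vt'\|^2\le\norm{\vt'}^2$, the lemma follows.
\epf

\subsection{Estimates along a chain}

We now prove Proposition \ref{th:obs}. We drop the subscript $z$. By adding a constant to all the $\e_j$, and letting it tend to zero at the end, we may assume that they are positive. Define
\[
E_n=\sqrt L\sum_j\jb{n-j}^{-5/4}\e_j,\qquad z_n=\sup_{I_n}\,(z^2+\Omega^{-2}\dot z^2)^{1/2},
\]
and
\[
v_n=z_n/E_n,\qquad v_n^*=\sup_{j>n}\ \jb{j-n}^{-1/4}v_j .
\]
The sequence $v_n$ has finite support. We have $E_j\le\jb{n-j}^{5/4}E_n$ and $\sum_j\jb{n-j}^{-5/4}E_j\le CE_n$. In this subsection $C$ and $c$ do not depend on $\ell$, $L$ or $\la$.

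\step{1}{From one block to the next}
Let $f_n=\norm f_{L^2(I_n)}$ and $d_n=\sup_{I_n}|\psi-\rho z|$. By \eqref{adj} and \eqref{a.bd},
\[
d_n\le C\sum_{j\ge n}\jb{j-n}^{-3/2}f_j,\qquad f_n\le\e_n+C|\la|\sqrt L\,(z_n+d_n).
\]
If $|\la|L$ is small, iteration gives
\begin{equation}\label{f.est}
\begin{split}
d_n+\sqrt Lf_n&\le C\sum_{j\ge n}\jb{j-n}^{-3/2}\big(\sqrt L\,\e_j+|\la|Lz_j\big)\\
&\le CE_n\big(1+|\la|L(v_n+v_n^*)\big).
\end{split}
\end{equation}
The equation $\ddot z+\Omega^2z=f$ yields $z_n\le z_{n+1}+C\sqrt Lf_n$. Hence there is a constant $C_1$ such that
\begin{equation}\label{step}
v_n\le\tfrac12C_1(1+v_n^*).
\end{equation}

\step{2}{The chain}
Fix $n$ and put $M=\la^{-2}$, which we may assume exceeds $C_1$. Let $n_0$ maximize $\jb{j-n}^{-1/4}v_j$ over $j\in\Z$. As long as $v_{n_i}>M$, let $n_{i+1}>n_i$ attain the supremum defining $v^*_{n_i}$. By \eqref{step},
\begin{equation}\label{up}
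v_{n_i}\le C_1\jb{n_{i+1}-n_i}^{-1/4}v_{n_{i+1}} .
\end{equation}
The process stops at some $n_N$ with $v_{n_N}\le M$. We call $n_0,\dots,n_N$ the nodes.

We shall prove that at most $N/2$ of the nodes $n_0,\dots,n_{N-1}$ are good. Then \eqref{up} and \eqref{Lambda} give
\[
v_n,\ v_n^*\le\jb{n_0-n}^{-1/4}v_{n_0}\le M\Lambda_n ,
\]
and \eqref{obs} follows from \eqref{f.est}. We may assume that $N\ge1$.

Each node was chosen as a maximizer. Since $\jb{i+j}\le\jb i\jb j$, this implies
\begin{equation}\label{dom}
v_j,\ v_j^*\le\jb{j-n_i}^{1/4}\,v_{n_i}\qquad\text{for all }j>n_{i-1},
\end{equation}
with no restriction on $j$ when $i=0$. By \eqref{up} and \eqref{dom},
\[
|\log v_{n_{i+1}}-\log v_{n_i}|\le C\log\jb{n_{i+1}-n_i},\qquad v_{n_i}\ge M/C_1 .
\]
Let $\vt$ be the function which equals $\log v_{n_i}$ at $t=n_iL$, is linear between these points, and is constant outside them. Then
\begin{equation}\label{theta}
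|\vt'|\le C/L,\qquad\norm{\vt'}_{L^2}^2\le CN/L,\qquad e^{-\vt}\le C_1/M\le1 .
\end{equation}

Let $t\in I_j$ and let $n_i$ be a node nearest to $j$. Then \eqref{dom} applies. By the concavity of the logarithm, $|\vt(t)-\log v_{n_i}|\le C\log(1+\jb{j-n_i})$. With \eqref{f.est} this shows that
\[
|\psi(t)|\,e^{-\vt(t)}\le CE_j\jb{j-n_i}^C .
\]
Consequently, for {\it every} node $n'$,
\begin{equation}\label{flat}
|a\psi|\,e^{-\vt}\le C|\la|\,E_{n'}\jb{j-n'}^{C}\qquad\text{on }I_j,\quad j\in\Z .
\end{equation}
Thus the weight $e^{-\vt}$ removes all the exponentially large peaks of $\psi$.

\step{3}{Good nodes}
Let $n'$ be one of $n_0,\dots,n_{N-1}$, and suppose that $I_{n'}$ is good, with $t_*$ as in \eqref{good}. Put
\[
g(t)=\ell^{-1/2}\chi\Big(\frac{t-t_*}\ell\Big),\qquad \varphi(t)=\tilde\chi\Big(\frac{t-t_*}\ell\Big)e^{-i\omega_*t}.
\]
We claim that $\dist(g,\mathcal V)\ge c$, where $\mathcal V$ is the space in Lemma \ref{th:mult}.

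Let $We^\vt$ be the orthogonal projection of $g$ onto $\mathcal V$. Then $\|We^\vt\|_{L^2}\le1$. The spectrum of $W\varphi$ lies in the set where $\hat\phi=1$. Hence
\[
\int a\psi\,W\varphi\,dt=\int(\cR z-f)\,W\varphi\,dt=\int(\cR z-\cO z)\,W\varphi\,dt .
\]
By \eqref{theta}, the right side is at most $CE_{n'}/M$ in modulus. By \eqref{flat} and $\ell\le L$, we have $\|a\psi e^{-\vt}\varphi\|_{L^2}\le C|\la|\sqrt\ell\,E_{n'}$. Therefore
\begin{equation}\label{upper}
\Big|\int a\psi\,e^{-\vt}g\,\varphi\,dt\Big|\le C|\la|\sqrt\ell\,E_{n'}\dist(g,\mathcal V)+C\la^2E_{n'} .
\end{equation}

On the other hand, $v_{n'}>M$, and $v_{n'}^*\le v_{n'}$ by \eqref{dom}. So \eqref{f.est} and \eqref{theta} show that, on the support of $g$,
\[
\psi\,e^{-\vt}=\rho\,z_{n'}e^{-\vt(t_*)}\Big(\cos(\Omega t+\theta)+O\big(M^{-1}+|\la|L+\ell/L\big)\Big)
\]
for some $\theta$, and that $z_{n'}e^{-\vt(t_*)}\ge cE_{n'}$. By \eqref{good}, the left side of \eqref{upper} is at least $c|\la|\sqrt\ell\,E_{n'}$ when $\ell$ is large and $\la$ is small. This proves the claim.

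The functions $g$ attached to different good nodes have disjoint supports, and $\norm{g'}^2\le C\ell^{-2}$. By Lemma \ref{th:mult} and \eqref{theta}, the number of good nodes among $n_0,\dots,n_{N-1}$ is at most
\[
CN(\ell^{-2}+L^{-1})\le N/2
\]
for large $\ell$. Proposition \ref{th:obs} is proved.
\epf

\subsection{Choice of the constants}

Fix $\ell$ and $C_1$ as in Proposition \ref{th:obs}. For $a=\la V''(Q)$, bound the eighth power of the supremum in \eqref{Lambda} by the sum over all chains. Lemma \ref{th:blocks} gives
\begin{equation}\label{moment}
\int\Lambda_n^8\,d\gamma\le\sum_{n_0}\jb{n-n_0}^{-2}\sum_{N\ge0}\Big(C_1^8\sum_{j\ge1}\jb j^{-2}\Big)^N2^N\e^{N/2}\le C
\end{equation}
if $\e$ is small. The bound is uniform in $n$ and $\al$. We fix such an $\e$, then $L$ by Lemma \ref{th:blocks}, and then $\la_0$. From now on $0<|\la|<\la_0$ is fixed, and the constants may depend on it.

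\section{Linear response}

Let $B=b(Q(t_1),\dots,Q(t_n))$, where $0\le b\le1$ and $b$ is $C^1$ with bounded derivatives. We measure how much $B$ depends on times near zero by
\[
|B|_*=\sum_i\jb{t_i}^{-2/3}\norm{\pd_ib}_\infty .
\]

\begin{proposition}\label{th:resp}
Let $m(\al)=\int b(Q^\al(t_1),\dots,Q^\al(t_n))\,d\mu$. There is a constant $C$, independent of $b$, $n$ and the times $t_i$, such that
\[
|m'(\al)|\le C\big(m(\al)^{1/2}+|B|_*\big)\qquad(|\al|\le1).
\]
\end{proposition}

\subsection{Preliminaries}

Choose a multiple $T$ of $L$ larger than all the $|t_i|$. Constants written $C_T$ may depend on $T$, and the others do not. In this section we consider coefficients $a$ which satisfy \eqref{a.bd} and equal $\la V_\infty''(\cos\Omega t)$ for $|t|>T$. All the blocks outside $[-T,T]$ are then good, so $\Lambda_n\le C_T$. We write $\Lambda(t)=\Lambda_n$ for $t\in I_n$. If $a=\la V''(Q)$ on $[-T,T]$, then \eqref{moment} still holds, since we have only removed bad blocks.

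Let $\norm y_s=\|\jb t^sy\|_{L^2}$. Let $\cK$ be the Hilbert space of pairs $\bv=(y,u)$ with $\norm\bv^2=\norm y_{2/3}^2+\norm u_{2/3}^2$. Let $\mathcal Z$ be the Hilbert space of $z$ such that $z$, $\dot z$ and $\ddot z$ have finite norm $\norm\cdot_{-2/3}$. Convolution with $\jb t^{-5/4}$ is bounded for this norm, because $2/3<5/4-1/2$. So the operator
\[
\cB:\mathcal Z\to\cK,\qquad\cB z=\jb t^{-4/3}(\cR z,\cO z),
\]
is bounded, and \eqref{obs} extends to $\mathcal Z$ by density. It gives
\begin{gather}
\norm z_{\mathcal Z}\le C_T\norm{\cB z},\label{below}\\
|\psi_z(t)|\le C\Lambda(t)\jb t^{2/3}\norm{\cB z},\qquad
\norm{\psi_z/\Lambda}_{-2/3}\le C\norm{\cB z}.\label{psi.est}
\end{gather}
By \eqref{below} the range of $\cB$ is closed. By \eqref{psi.est}, for each $t$ there is a unique $\bv^t=(y^t,u^t)=\cB z^t$ such that
\begin{equation}\label{vt}
(\bv^t,\cB z)=\psi_z(t)\quad\text{for all }z\in\mathcal Z,\qquad\text{and}\qquad\|\bv^t\|\le C\Lambda(t)\jb t^{2/3}.
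\end{equation}

The next lemma shows that $y^t$ is a solution of the linearized equation with an impulse at time $t$.

\begin{lemma}\label{th:traj}
Let $\bv=(y,u)\in\cK$, and let $F=\kappa_0\delta_{t_0}+F_1$ with $\kappa_0\in\R$ and $\norm{F_1}_{2/3}<\infty$. Suppose that
\begin{equation}\label{weak}
\int(y+\phi*u)f_z\,dt=\int\psi_z\,dF\qquad\text{for all }z\in C_c^\infty(\R).
\end{equation}
Then $y$ is continuous and $y=\zeta_X+\cS F$, where
\begin{equation}\label{X}
X=X(\bv,F)=\kappa_1h_1+\kappa_2h_2-\int u(\tau)\tilde\pi_\tau\,d\tau+\int_{\tau<0}\pi_\tau\,dF(\tau)\in\cH .
\end{equation}
The numbers $\kappa_1,\kappa_2$ are linear in $(\bv,F)$ and are bounded by $C(\norm\bv+\norm{F_1}_{2/3}+|\kappa_0|)$. Moreover
\begin{equation}\label{point}
|y(t)|\le C\jb t^{-2/3}\big(\norm\bv+\norm{F_1}_{2/3}\big)+C|\kappa_0|\jb{t-t_0}^{-3/2}.
\end{equation}
\end{lemma}

\pf Equation \eqref{weak} says that $w=y+\phi*u-G*F$ solves $\ddot w+\Omega^2w=\rho F$. So $w$ is $\kappa_1\cos\Omega t+\kappa_2\sin\Omega t$ plus the part of $\cS F$ coming from the term $\rho\,\Omega^{-1}\sin\Omega t$ in $S$. The function $G*F$ is the remaining part of $\cS F$ plus $\int_{\tau<0}S_c(t-\tau)\,dF(\tau)$. With \eqref{vectors} this proves \eqref{X}.

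By the Schwarz inequality, $\phi*u$ and $G*F$ satisfy the bound \eqref{point}. Hence so does the $L^2$ norm of $w$ on $[t-1,t+1]$. The differential equation for $w$ turns this into the same bound for $w(t)$ and $\dot w(t\pm)$. This gives \eqref{point} and the bound on $\kappa_1,\kappa_2$.
\epf

Since
\[
(\bv,\cB z)=\int(y+\phi*u)f_z\,dt+\int ay\,\psi_z\,dt,
\]
the vector $\bv^t$ satisfies \eqref{weak} with $F=\delta_t-ay^t$. Let $X^t=X(\bv^t,\delta_t-ay^t)$. From \eqref{vt} and \eqref{point},
\begin{equation}\label{y.est}
|y^0(t)|\le C\Lambda_0\jb t^{-2/3},\qquad|y^t(t)|\le C\Lambda(t).
\end{equation}

In the same way, every $\bv=(y,u)$ in $(\Ran\cB)^\perp$ satisfies \eqref{weak} with $F=-ay$. By \eqref{point}, the evaluation $\bv\mapsto y(t)$ on this subspace is represented by a vector $\bk^t=(\tilde y^t,\tilde u^t)$ with
\begin{equation}\label{k.est}
\tilde y^t(t)=\|\bk^t\|^2\le C\jb t^{-4/3}.
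\end{equation}
Let $\tilde X^t=X(\bk^t,-a\tilde y^t)$.

\subsection{Estimates}

We now prove Proposition \ref{th:resp}. Take $a=\la V''(Q)$ on $[-T,T]$, and let $X=X^0$. This is a random vector in $\cH$. By Lemma \ref{th:traj} and \eqref{lin},
\[
\pd_\al Q+D_XQ=y^0\qquad\text{on }[-T,T].
\]
Hence
\begin{equation}\label{split}
\pd_\al B=\sum_i\pd_ib\;y^0(t_i)-D_XB .
\end{equation}
By \eqref{y.est} and \eqref{moment}, the $\mu$-expectation of the sum is at most $C|B|_*$. We integrate the last term by parts.

\step{1}{The derivative of $X$}
We have $\bv^0=\cB(\cB^*\cB)^{-1}z_*$, where $z_*\in\mathcal Z$ represents the functional $z\mapsto\psi_z(0)$ and does not depend on $a$. By \eqref{below}, $\bv^0$ is a smooth function of $a\in L^\infty(-T,T)$, with derivatives bounded by $C_T$. Let $P$ be the orthogonal projection onto $\Ran\cB$. A variation $\dot a$ of $a$ gives $\dot\cB z=\jb t^{-4/3}(\dot a\psi_z,0)$, and so
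\begin{align*}
\dot\bv^0&=(1-P)\dot\cB z^0-\cB(\cB^*\cB)^{-1}\dot\cB^*\bv^0\\
&=\int_{-T}^T\dot a(t)\big[\psi_{z^0}(t)\,\bk^t-y^0(t)\,\bv^t\big]dt .
\end{align*}
The corresponding variation of $F=\delta_0-ay^0$ is
\[
\int_{-T}^T\dot a(t)\big[\psi_{z^0}(t)(-a\tilde y^t)-y^0(t)(\delta_t-ay^t)\big]dt .
\]
The map \eqref{X} is linear and does not involve $a$. Therefore, for $h\in\cH$,
\begin{equation}\label{DX}
D_hX=\la\int_{-T}^TV'''(Q(t))\;D_hQ(t)\,\big[\psi_{z^0}(t)\tilde X^t-y^0(t)X^t\big]dt .
\end{equation}
This is an integral of rank one operators. Its trace norm is at most $C_T$.

\step{2}{The trace}
The derivative $D_hQ$ solves $y=\zeta_h-\cS(ay)$. Hence $D_{\tilde X^t}Q=\tilde y^t$ on $[-T,T]$. The function $y^t$ solves this equation, for $h=X^t$, with the extra term $\cS\delta_t$. That term vanishes on the closed interval between $0$ and $t$. By uniqueness for Volterra equations, $D_{X^t}Q(t)=y^t(t)$. Thus
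\begin{equation}\label{trace}
\Tr DX=\la\int_{-T}^TV'''(Q(t))\big[\psi_{z^0}(t)\,\tilde y^t(t)-y^0(t)\,y^t(t)\big]dt .
\end{equation}
The derivative $D_hQ(t)$, which may be exponentially large, has disappeared from this formula. By \eqref{psi.est}, \eqref{y.est}, \eqref{k.est} and the Schwarz inequality,
\[
|\Tr DX|\le C\|\bv^0\|\,\norm\Lambda_{-2/3}\le C\Lambda_0\norm\Lambda_{-2/3}.
\]

\step{3}{Integration by parts}
By \eqref{X} we have $X=\cT\bw$, where $\bw=(\kappa_1,\kappa_2,ay^0,u^0)\in\R^2\times\cK$ and $\norm\bw\le C\Lambda_0$. The operator $\cT:\R^2\times\cK\to\cH$ is fixed. It is Hilbert--Schmidt, because $\jb t^{-2/3}\in L^2$. So $\cT^*x$ is a Gaussian vector in $\R^2\times\cK$ with all moments finite.

For fixed $T$, both $\bw$ and the trace norm of $DX$ are bounded. We may therefore expand $X$ in an orthonormal basis of $\cH$ and integrate by parts in each coordinate. Taking the density of $\mu$ into account, we obtain
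\[
\int D_XB\,d\mu=\int BZ\,d\mu,\qquad Z=(\cT^*x,\bw)-\Tr DX+\la V'(q_0)\,\zeta_X(0).
\]
We have shown that
\[
|Z|\le C\Lambda_0\big(\norm{\cT^*x}+\norm\Lambda_{-2/3}+1+|q_0|\big).
\]
By \eqref{moment}, $Z$ is bounded in $L^4(\gamma)$, and hence in $L^2(\mu)$, uniformly in $T$ and $\al$. Since $0\le B\le1$, it follows that $|\int BZ\,d\mu|\le Cm(\al)^{1/2}$. Together with \eqref{split}, this proves Proposition \ref{th:resp}.
\epf

\section{Mixing}

In this section $Q_t=q_0\circ\Phi_t$ is the path without a kick, and $U_tf=f\circ\Phi_t$. Let $\mathcal F$ be the $\sigma$-algebra generated by all the $Q_t$. All $\sigma$-algebras are taken modulo null sets.

By \eqref{Q.eq}, the paths $Q$ and $\zeta_x$ determine each other. So $\mathcal F$ is also generated by the variables $(A^ne_0,q)$ and $(A^ne_0,p)$, $n\ge0$. The components of $q$ and $p$ orthogonal to all the $A^ne_0$ are independent of $\mathcal F$, and they follow the harmonic flow. By A0 this Gaussian flow has absolutely continuous spectrum, so it is mixing. A product of mixing flows is mixing. It is therefore enough to prove \eqref{mix} on $L^2(\mathcal F)$.

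\subsection{The remote past and the remote future}

Let $\mathcal C_+$ be the set of weak limits in $L^2(\mu)$ of sequences $B_n$ with $|B_n|_*\to0$, where each $B_n$ is an observable as in Section 4 which involves only positive times. Define $\mathcal C_-$ in the same way with negative times.

\begin{lemma}\label{th:remote}
The set $\mathcal C_\pm$ consists of all the $[0,1]$-valued functions measurable with respect to a certain $\sigma$-algebra $\mathcal A_\pm$. If $E\in\mathcal A_+\cap\mathcal A_-$, then
\begin{equation}\label{quad}
\mu(E\,\triangle\,K_\al^{-1}E)\le C\al^2\qquad(|\al|\le1).
\end{equation}
\end{lemma}

\pf The set $\mathcal C_\pm$ is weakly closed and contains the constants in $[0,1]$. If it contains $g$, $h$ and $h'$, then it contains $gh+(1-g)h'$. Indeed, replace the three functions by their approximants, and let the indices for $h$ and $h'$ tend to infinity much faster than the index for $g$.

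By induction, $\mathcal C_\pm$ contains $\Psi(g_1,\dots,g_n)$ whenever $g_i\in\mathcal C_\pm$ and $\Psi:[0,1]^n\to[0,1]$ is affine in each variable. Repetitions among the $g_i$ are allowed. So by Bernstein approximation the same is true for every continuous $\Psi:[0,1]^n\to[0,1]$. The first statement follows, with $\mathcal A_\pm$ the $\sigma$-algebra generated by $\mathcal C_\pm$.

Apply Proposition \ref{th:resp} to $B=B_-B_+$, where $B_-$ involves only negative times and $B_+$ only positive times. Then $m(\al)=\int B_-\cdot B_+\circ K_\al\,d\mu$. The function $(m+|B|_*^2)^{1/2}$ is Lipschitz in $\al$, so
\[
m(\al)^{1/2}\le m(0)^{1/2}+|B_-|_*+|B_+|_*+C|\al| .
\]
The image of $\mu$ under $K_\al$ has density $e^{\al p_0-\al^2/2}\in L^2(\mu)$. Hence we may pass to weak limits, first in $B_-$ and then in $B_+$. For $g_\pm\in\mathcal C_\pm$ we get
\[
\Big(\int g_-\cdot g_+\circ K_\al\,d\mu\Big)^{1/2}\le\Big(\int g_-g_+\,d\mu\Big)^{1/2}+C|\al| .
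\]
The choices $(g_-,g_+)=(1_E,1-1_E)$ and $(1-1_E,1_E)$ give \eqref{quad}.
\epf

\begin{lemma}\label{th:trivial}
Let $\mathcal A\subset\mathcal F$ be a $\sigma$-algebra which is invariant under the flow. If \eqref{quad} holds for all $E\in\mathcal A$, then $\mathcal A$ is trivial.
\end{lemma}

\pf Let $\mathcal D$ be the space of smooth functions of finitely many coordinates whose derivatives all have polynomial growth. For a finitely supported vector $X=(X^q,X^p)$, put $\pd_X^*\varphi=-\pd_X\varphi+(\pd_XH)\varphi$. Let $\mathcal E$ be the space of those $X$ for which
\begin{equation}\label{null}
\int_E\pd_X^*\varphi\,d\mu=0\qquad\text{for all }E\in\mathcal A,\ \varphi\in\mathcal D .
\end{equation}
By \eqref{quad} and H\"older's inequality, $\int(1_E\circ K_\al-1_E)\varphi\,d\mu=O(|\al|^{3/2})$. Differentiating at $\al=0$, we see that $(0,e_0)\in\mathcal E$.

The generator $\mathcal L$ of the flow maps $\mathcal D$ into itself. Let $X\in\mathcal E$. Replace $E$ by $\Phi_tE$ in \eqref{null} and differentiate at $t=0$. This gives $\int_E\mathcal L\pd_X^*\varphi\,d\mu=0$. We also have $\int_E\pd_X^*\mathcal L\varphi\,d\mu=0$. A direct computation shows that
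\[
(\pd_X^*\mathcal L-\mathcal L\pd_X^*)\varphi=\pd_{X'}^*\varphi-\la X_0^q\,\pd^*_{(0,e_0)}\big(V''(q_0)\varphi\big),\qquad X'=(X^p,-AX^q).
\]
The last term integrates to zero over $E$. Hence $X'\in\mathcal E$. By induction, $\mathcal E$ contains $(A^ne_0,0)$ and $(0,A^ne_0)$ for all $n$.

Now multiply the test function by $e^{\la V(q_0)}$ and by a cutoff in $q_0$, and then remove the cutoff. We find that the weak derivatives of $1_E$ with respect to $\gamma$ vanish in all these directions. So the conditional expectation of $1_E$ under $\gamma$, given finitely many of the corresponding Gaussian coordinates, is constant. These coordinates generate $\mathcal F$. By the martingale convergence theorem, $1_E$ is constant.
\epf

\subsection{Proof of Theorem \ref{th:main}}

Let $t_n\to+\infty$ be a sequence along which $U_{t_n}$ converges weakly on $L^2(\mathcal F)$ to an operator $J$. Then $U_{-t_n}\to J^*$ weakly. The operator $J$ lies in the commutative von Neumann algebra generated by the $U_t$, so it is normal. Hence $\Ran J$ and $\Ran J^*$ have the same closure, and they generate the same $\sigma$-algebra $\mathcal A$. This $\sigma$-algebra is invariant under the flow.

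The observables $B$ of Section 4 span a dense subspace of $L^2(\mathcal F)$. For each of them $|U_{\pm t_n}B|_*\to0$, and so $JB\in\mathcal C_+$ and $J^*B\in\mathcal C_-$. It follows that $\mathcal A\subset\mathcal A_+\cap\mathcal A_-$. By Lemmas \ref{th:remote} and \ref{th:trivial}, $\mathcal A$ is trivial. Thus $Jf$ is constant for every $f$, and this constant is $\int f\,d\mu$.

Every sequence of times tending to $+\infty$ has a subsequence of this kind. This proves \eqref{mix} as $t\to+\infty$, and the limit $t\to-\infty$ follows by taking adjoints. The last statement of the theorem follows by approximating $d\mu_0/d\mu$ in $L^1(\mu)$ by bounded functions.
\epf

\end{document}
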